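\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbf R}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\hh}{\mathfrak h}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{\bf The Euler Limit of the Boltzmann Equation\\ for Riemann Problems of Arbitrary Amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Riemann solution without vacuum of the compressible Euler equations is a limit of nonnegative solutions of the hard sphere Boltzmann equation as the Knudsen number tends to zero. The waves may have any strength, the tangential velocity may jump, and the convergence holds on every bounded time interval, including the initial time. No stability hypothesis is made on the shock layers. Instead we show that a shock layer amplifies perturbations at most polynomially, apart from finitely many modes which can be removed through the initial data, and we construct approximate solutions with almost exponentially small error. Together with the theorem of Deng, Hani and Ma, this derives these Riemann solutions from the Newtonian dynamics of a dilute gas of hard spheres.\\[2mm]
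{\it Mathematics Subject Classification:} 35Q20, 76P05, 35L67, 82C40.\\
{\it Key words and phrases:} Hydrodynamic limit, Boltzmann equation, Riemann solution, strong shock wave.
\end{abstract}
\tableofcontents

\section{Introduction}

The distribution $f(t,X,\xi)$ of positions and velocities in a dilute gas obeys the Boltzmann equation
\[
f_t+\xi\cdot\nabla_Xf=\frac1\e Q(f,f),
\]
where the Knudsen number $\e$ measures the mean free path. As $\e\to0$, collisions drive $f$ to a local Maxwellian whose parameters formally solve the compressible Euler equations. Justifying this passage is one half of Hilbert's sixth problem for dilute gases. The other half, the passage from Newton's laws to the Boltzmann equation, was carried out for long times by Deng, Hani and Ma \cite{DHM}. Their derivation of the Euler equations concerns smooth flows; see also \cite{BGSS}.

The basic discontinuous flows are the Riemann solutions. Huang, Wang, Wang and Yang \cite{HWWY} constructed Boltzmann solutions converging to a superposition of a rarefaction wave, a contact discontinuity and a shock, on time intervals $[h,T]$ with $h>0$. Choe, Kang and Kim \cite{CKK} recently obtained convergence in $L^2$ from $t=0$ for a class of well-prepared data. Both theorems require the total wave strength to be small. The purpose of this paper is to remove that requirement.

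There are three obstacles. The first is the shock layer itself. The constructions of Boltzmann shock profiles in \cite{CN,LY1,LY2,MZ} are perturbative; see \cite{Z} for a discussion of the large amplitude problem. We need strong profiles at which the linearized steady equation is solvable. We obtain them for a dense set of Mach numbers, from a priori bounds and a parity argument.

The second obstacle is that a strong profile is not known to be stable. We do not prove that it is. We show that it has at most finitely many exponentially growing modes, and that the linearized flow grows at most polynomially on their complement. The growing modes are removed by a finite-dimensional correction of the initial data. Polynomial growth is not robust under perturbation, but it limits the amplification of errors over a macroscopic time to $\exp(C\e^{-\kappa_0})$ for some $\kappa_0<1$.

The third obstacle is that we therefore need an approximate solution with error $\exp(-\e^{-\kappa})$, where $\kappa$ is arbitrarily close to $1$. The rarefaction and contact waves emit sound, which reaches the shocks. We describe it by two correctors, built by iteration in Gevrey classes. Corrector I carries the sound forward in time to the shocks. Corrector II continues it through each shock layer and is solved backward in time on the upstream side, so that the shock never has to be displaced.

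We now state the problem. In slab symmetry the equation is
\begin{equation}\label{B}
f_t+\xi_1f_x=\frac1\e Q(f,f),\qquad x\in\R,\quad \xi=(\xi_1,\xi_\perp)\in\R^3 .
\end{equation}
For hard spheres, $Q(f,g)=Q^+(f,g)-\frac12(f\nu_g+g\nu_f)$, where
\[
Q^+(f,g)(\xi)=\iint|\xi-\xi_*|f(\xi')g(\xi'_*)\,d\Omega\,d\xi_*,\qquad
\nu_f(\xi)=\int|\xi-\xi_*|f(\xi_*)\,d\xi_* .
\]
Here $\xi',\xi_*'=\frac12(\xi+\xi_*\pm|\xi-\xi_*|\Omega)$, and $d\Omega$ is the uniform probability measure on $\mathbf S^2$. Solutions are continuous functions that satisfy \eqref{B} classically along characteristics. For a state $U=(\rho,u,\theta)$ with $\rho,\theta>0$ and $u\in\R^3$, put
\[
M_U=\frac{\rho}{(2\pi\theta)^{3/2}}e^{-\frac{|\xi-u|^2}{2\theta}},\qquad
[g]=\int(1,\xi,|\xi|^2)\,g\,d\xi,\qquad |g|_\beta=\sup_\xi e^{\beta|\xi|^2}|g(\xi)| .
\]
The Euler equations of a monatomic gas, with pressure $\rho\theta$, are
\begin{equation}\label{E}
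[M_U]_t+[\xi_1M_U]_x=0 .
\end{equation}
Their characteristic speeds are $u_1$ and $u_1\pm\sqrt{5\theta/3}$.

Let $\widetilde U$ be the self-similar entropy solution of \eqref{E} with data $U_\pm$ for $\pm x>0$, and suppose that it contains no vacuum. It consists of a 1-wave from $U_-$ to a state $U_*$, a contact discontinuity from $U_*$ to $U^*$, and a 3-wave from $U^*$ to $U_+$; see \cite{Sm}. Each outer wave is a Lax shock or a rarefaction wave, and any wave may be absent. Let $\Gamma$ be the union of the origin and the lines of discontinuity, and set
\[
\Sigma_{h,T}=\{(t,x):\ 0\le t\le T,\ \operatorname{dist}((t,x),\Gamma)\ge h\}.
\]

\begin{theorem}\label{T1}
Let $\widetilde U$ be any Riemann solution of \eqref{E} without vacuum. There are constants $\beta,C>0$ and, for all small $\e$, solutions $f^\e$ of \eqref{B} on time intervals $[0,T_\e]$ with $T_\e\to\infty$, such that $0\le f^\e\le Ce^{-\beta|\xi|^2}$ and
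\[
\lim_{\e\to0}\ \sup_{(t,x)\in\Sigma_{h,T}}\big|f^\e(t,x,\cdot)-M_{\widetilde U(t,x)}\big|_\beta=0\qquad\text{for all }h,T>0 .
\]
In particular $|f^\e-M_{\widetilde U}|_\beta\to0$ in $L^\infty([0,T];L^p_{\rm loc}(\R))$ for all $T,p<\infty$.
\end{theorem}

Now consider elastic spheres of diameter $d$ on the torus $(\R/\ell\mathbf Z)^3$, identified with a cube centered at the origin. The grand canonical ensemble with activity $\mu$ and density $f_0$ gives a nonoverlapping configuration of $N$ spheres a weight proportional to $\frac{\mu^N}{N!}\prod_if_0(X_i,\xi_i)$. Only the initial configuration is random.

\begin{theorem}\label{T2}
Let $\widetilde U$ be as in Theorem \ref{T1}. There are parameters $(\ell_n,d_n,\mu_n,f_{0,n})$ with $\ell_n\to\infty$, $\mu_nd_n^2\to\infty$ and $\mu_nd_n^3\to0$ such that, for every $t\ge0$ and $\varphi\in C_c(\R^3\times\R^3)$,
\[
\frac1{\mu_n}\sum_i\varphi(X_i(t),\xi_i(t))\longrightarrow\iint\varphi(X,\xi)\,M_{\widetilde U(t,X_1)}(\xi)\,dX\,d\xi\qquad\text{in probability.}
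\]
\end{theorem}

\begin{remark}
All wave configurations are included, in particular two shocks of any Mach numbers enclosing an arbitrary contact discontinuity.
\end{remark}

\begin{remark}
As in \cite{HWWY}, the kinetic initial data are part of the construction. They converge to the Maxwellian of the Riemann data. We do not claim convergence for all data with this property, and we obtain no rate. In these respects the small amplitude theorem of \cite{CKK} gives more. The limit in Theorem \ref{T2} is an iterated one, in which $d_n$ is much smaller than the Knudsen number.
\end{remark}

We mention some further related work. The smooth Euler limit goes back to Nishida \cite{Ni} and Caflisch \cite{Ca}. Yu \cite{Yu} treated weak noninteracting shocks, following Goodman and Xin \cite{GX}. Rarefaction and contact waves were treated in \cite{XZ,HWY1,HWY2}. For viscous conservation laws, strong shocks were treated under an Evans function hypothesis in \cite{Ro,GMWZ}.

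Several ingredients of the proof are borrowed. Correcting the wave pattern by hyperbolic waves, with conditions imposed at the final time, is the idea of \cite{HWWY}. Optimally truncated iteration is due to Neishtadt \cite{Ne}. The parity argument is that of analytic global bifurcation theory \cite{Da,BT}. Large steady solutions in a slab were studied through their fluxes and entropy dissipation in \cite{AN}. The continuation of the resolvent through the origin is an operator version of the gap lemma \cite{GZ}. Other sources are named where they are used.

Section 2 constructs the approximate solution, and Section 3 proves the theorems. The two longest proofs, those of Propositions \ref{Pprof} and \ref{Pspec}, are in the Appendices.

\medskip\noindent{\bf Notations.} Let $\jx=(1+|\xi|^2)^{1/2}$ and $|g|'_b=|g/\jx|_b$. The continuous functions of $\xi$ with finite norm $|\cdot|_b$ or $|\cdot|_b'$ form the spaces $E_b$ and $E_b'$. We put $\hh_b=L^2(e^{2b|\xi|^2}d\xi)$. A function $g$ is \emph{microscopic} if $[g]=0$, and its \emph{flux} is $[\xi_1g]$. It is \emph{even} if it is even in $\xi_\perp$; we then regard $[g]$ as the vector in $\R^3$ of moments against $(1,\xi_1,|\xi|^2)$. We write
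\[
L_Fg=2Q(F,g)=-\nu_Fg+K_Fg,\qquad \cR(f)=\e(f_t+\xi_1f_x)-Q(f,f).
\]
Constants $c,C$ never depend on $\e$.

\section{Approximate Wave Patterns}

We first collect facts on the collision operator. We then introduce the individual waves and the two correctors, and finally superpose them.

\subsection{Collision Operator}

Carleman's representation \cite{Car} reads
\begin{equation}\label{carl}
\pi Q^+(f,g)(\xi)=\iint f(\xi+p)g(\xi+q)\,\delta_0(p\cdot q)\,dp\,dq=(A_f,\mathcal TA_g)_{L^2(\mathbf S^2)} .
\end{equation}
Here $A_f(n)=\int_0^\infty f(\xi+rn)\,r\,dr$, and $\mathcal T$ is integration over great circles. The operator $\mathcal T$ multiplies spherical harmonics of degree $l$ by $2\pi P_l(0)$, where $P_l$ is the Legendre polynomial. These numbers tend to zero.

\begin{lemma}\label{LK}
Let $0<b<\beta$ and $|F|_\beta\le1$.
\begin{enumerate}
\item[(1)] $|Q(f,g)|_b'+|Q^+(f,g)|_b'\le C|f|_b|g|_b$.
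\item[(2)] $|Q^+(F,g)|+|K_Fg|\le C\jx^{-1}e^{-b|\xi|^2}|g|_b$, and $|K_Fg|_b\le\delta|g|_b+C_\delta\int|g|\,d\xi$ for every $\delta>0$. The operator $K_F$ is compact on $\hh_b$, with norm at most $C$.
\item[(3)] Let $f(x),g(x)$ be bounded in $E_b$ and $\xi_1f_x,\xi_1g_x$ be bounded in $E_b'$. Then $Q^+(f,g)$ and $\nu_f$ have a modulus of continuity on $\R\times\{|\xi|\le R\}$ depending only on these bounds, $b$ and $R$. In particular, $K_F$ is compact on $E_b$ if $F\in E_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the conservation of energy in a collision.

For (2), let $n=(\zeta-\xi)/|\zeta-\xi|$. The integral of $|F|$ over the plane through $\xi$ normal to $n$ is at most $Ce^{-\beta(\xi\cdot n)^2}$. Also $|\xi|^2-|\zeta|^2=(\xi\cdot n)^2-(\zeta\cdot n)^2$. After conjugation by $e^{b|\xi|^2}$, the kernel of $Q^+(F,\cdot)$ is therefore bounded by
\[
C|\xi-\zeta|^{-1}e^{-c(\xi\cdot n)^2-c(\zeta\cdot n)^2},
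\]
and so is the kernel of $g\mapsto F\nu_g$. This bound is symmetric. In polar coordinates about $\xi$, its integral in $\zeta$ is at most $C/\jx$. The part of the kernel outside $\{|\xi|,|\zeta|\le R,\ |\xi-\zeta|\ge1/R\}$ thus has small norm on $L^\infty$ and, by Schur's test, on $L^2$. The remaining part is bounded with compact support.

For (3), $A_f$ and $A_g$ are bounded in $L^2$ when $|\xi|\le R$. Approximating $\mathcal T$ by operators of finite rank, it suffices to consider $\nu_f$ and the integrals $\int f(x,\zeta)Y(n)|\zeta-\xi|^{-1}d\zeta$ with $Y$ smooth. These are equicontinuous in $\xi$ by continuity of translations in $L^1_{\rm loc}$. They are equicontinuous in $x$ because
\[
|f(x,\zeta)-f(x',\zeta)|\le C\langle\zeta\rangle e^{-b|\zeta|^2}\min(1,|x-x'|/|\zeta_1|).
\]
Compactness on $E_b$ follows from this and (2).
\end{proof}

\begin{lemma}\label{LM}
Let $M$ be a Maxwellian with $|M|_\beta<\infty$, and let $0<b<\beta$. The kernel of $L_M:E_b\to E_b'$ is $\mathfrak N_M=\operatorname{span}\{M,\xi M,|\xi|^2M\}$, and its range consists of the microscopic functions. The operator $\lambda+ik\xi_1-L_M$ is invertible if $\re\lambda\ge0$, $k\in\R$ and $(\lambda,k)\ne0$. If $2b\le\beta$, the same holds on $\hh_b$, with domain $\jx^{-1}\hh_b$. There the inverse has norm at most $C(1+1/\re\lambda)$, locally uniformly in $M$.
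\end{lemma}

\begin{proof}
On $\hh_M=L^2(M^{-1}d\xi)$, $K_M$ is compact and $L_M$ is self-adjoint and nonpositive with kernel $\mathfrak N_M$; see \cite{CIP}. We transfer this by the splitting of \cite{Ca,GMM}. Let $2b\le\beta$, so that $\hh_M\subset\hh_b$, and put $K^c=1_{|\xi|\le R}K_M$. For large $R$, $K_M-K^c$ is small on both spaces. Hence $T=(\lambda+ik\xi_1-L_M+K^c)^{-1}$ is uniformly bounded on both. Also $K^c$ maps $\hh_b$ into $\hh_M$.

If $g\in\hh_b$ and $(\lambda+ik\xi_1-L_M)g=0$, then $g=TK^cg\in\hh_M$. The energy identity gives $g\in\mathfrak N_M$, and then $(\lambda+ik\xi_1)g=0$. This identifies the kernel in $\hh_b$. It does so also in $E_b$ for any $b<\beta$, since $E_b\subset\hh_{b/2}$. The operators have index zero by Lemma \ref{LK}, which identifies the ranges.

Finally, the inverse on $\hh_b$ is $T+r_MK^cT$. Here $r_M$ is the inverse on $\hh_M$, whose norm is at most $1/\re\lambda$.
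\end{proof}

We write $f^-=\max(-f,0)$.

\begin{lemma}\label{Lpos}
Given $0<b<\beta$ and $C_0,\nu_0>0$, there are $R,\delta>0$ with the following property. Let $f_\tau+\xi_1f_y=Q(f,f)+S$ on $[0,\tau_1]\times\R$. Suppose that $f\ge0$ for $|\xi|\le R$, and that $|f-F|_b\le\delta$ for some $F(\tau,y,\xi)$ with $|F|_\beta\le C_0$ and $\nu_F\ge\nu_0\jx$. Then
\[
\sup_y|f^-(\tau)|_b\le 2e^{-\nu_0\tau/4}\sup_y|f^-(0)|_b+C\sup|S|_b' .
\]
\end{lemma}

\begin{proof}
We have $\nu_f\ge\nu_0\jx/2$ and $Q^+(f,f)\ge-2Q^+(|f|,f^-)$. Since $f^-$ vanishes for $|\xi|\le R$, Lemma \ref{LK} gives
\[
\Big(\partial_\tau+\xi_1\partial_y+\frac{\nu_0}2\jx\Big)f^-\le\jx e^{-b|\xi|^2}\big(C(R^{-2}+\delta)|f^-|_b+|S|_b'\big).
\]
Choose $C(R^{-2}+\delta)\le\nu_0/8$ and integrate along characteristics.
\end{proof}

\subsection{Shock Profile}

Equation \eqref{B} is invariant under Galilean transformations and reflection. It is also invariant under changes of the units of density and velocity, if $t$ and $x$ are multiplied by suitable constants. Each Lax shock therefore has a \emph{normalized frame}, in which it is at rest, $u_\perp=0$, and the fluxes of mass and momentum equal $1$.

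Let $M^u$ be the Maxwellian with state $(1/u,(u,0,0),u(1-u))$. Its flux is $(1,1,5u-4u^2)$. In the normalized frame, the upstream and downstream states and their common flux are
\begin{equation}\label{ends}
M_-=M^{5/8+a},\qquad M_+=M^{5/8-a},\qquad (1,1,\cE),\quad \cE=\tfrac{25}{16}-4a^2>1 .
\end{equation}
As $a$ increases from $0$ to $3/8$, the Mach number increases from $1$ to $\infty$. All characteristic speeds of $M_-$ are positive, and none of those of $M_+$ is zero. A shock profile solves
\begin{equation}\label{prof}
\xi_1F_z=Q(F,F),\qquad z\in\R,
\end{equation}
with limits $M_\pm$ at $\pm\infty$.

Given $b>0$, let $\cY$ be the space of continuous, even, microscopic functions $S(z,\xi)$ with norm $\sup_z|S|_b'$. Let $\cX$ be the space of continuous even functions $g$ with zero flux and $\xi_1g_z\in\cY$, with norm $\sup_z(|g|_b+|\xi_1g_z|_b')$. Put $\cL_F=\xi_1\partial_z-L_F:\cX\to\cY$.

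\begin{proposition}\label{Pprof}
Let $0<a_1<3/8$. There are $\beta_0,C_0,\nu_0>0$ such that the following holds for each $b\in(0,\beta_0)$. For all $a$ outside a discrete subset of $(0,a_1)$, there are a continuous even solution $F>0$ of \eqref{prof} and a number $\gamma_0>0$ such that:
\begin{enumerate}
\item[(1)] $|F|_{\beta_0}\le C_0$, $\nu_F\ge\nu_0\jx$, and $|F(z)-M_\pm|_b\le Ce^{-\gamma_0|z|}$ for $\pm z\ge0$;
\item[(2)] $\cL_F$ has a bounded right inverse $\mathcal S:\cY\to\cX$. It stays uniformly bounded when both norms are weighted by $1/w(z)$, for any Lipschitz $w$ with $0<w\le1$ and $|w'|\le\gamma_0w$.
\end{enumerate}
\end{proposition}

The proof is in Section \ref{A1}. We call these values of $a$ \emph{admissible}.

\subsection{Rarefaction Wave and Contact Wave}\label{Sreg}

We first fix the velocity weights. Join $U_*$ to $U^*$ by an analytic path on which $\rho\theta$ and $u_1$ are constant. Choose $\beta_1>0$ so that $|M_U|_{2\beta_1}$ is bounded on this path and on the range of $\widetilde U$. Choose $a_1$ larger than the parameters of the shocks of $\widetilde U$. Choose $b<\beta_0$ so small that passing to a normalized frame maps $E_{\beta_1}$ into $E_b$. Then choose $\beta\le\beta_1/2$ so small that passing back maps $E_b$ into $E_{2\beta}$. We do this uniformly for all shocks near those of $\widetilde U$.

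Fix $T$ and a small $\delta>0$. Until the last step of the proof, constants may depend on both. We regularize $\widetilde U$ as follows, using a monotone transition function that belongs to every Gevrey class of index $\sigma>1$. Such a function exists by the Denjoy--Carleman theorem.
\begin{itemize}
\item The contact discontinuity is replaced by a function of $x-u_{1*}t$ that runs through the chosen path on $[-\delta,\delta]$. This is an exact solution of \eqref{E}.
\item A rarefaction wave is replaced by a smooth simple wave with the same end states. At $t=0$ its characteristic speed is nondecreasing and varies only on $[-4\delta,-3\delta]$ for the first family, or on $[3\delta,4\delta]$ for the third.
\item A shock is replaced by one with the same downstream state, $U_*$ or $U^*$, and with an admissible parameter within $\delta$ of the original one. It starts from $x=-3\delta$ or $x=3\delta$.
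\end{itemize}
For some $t_0>0$ the resulting flow $U^\delta$ is defined for $t\ge-2t_0$, and its waves stay a positive distance apart. As $\delta\to0$, it converges to $\widetilde U$ uniformly on each $\Sigma_{h,T}$.

Let $U^m$ be the smooth flow obtained by deleting the shocks and extending their downstream states as constants. It belongs to every Gevrey class of index $\sigma>1$. The leading approximation is
\begin{equation}\label{f0}
f^0=M_{U^m}+\sum_{\rm shocks}\big(F(x/\e)-M_+\big),
\end{equation}
where each term of the sum is written in the normalized frame of its shock. We have $|f^0|_{2\beta}\le C$ independently of $\delta$.

\subsection{Corrector I}

Fix $0<\kappa<\kappa'<1$. Put
\[
N=\lceil\e^{-\kappa'}\rceil,\qquad \Lambda=N^{\sigma-1},
\]
where $\sigma\in(1,2)$ is so close to $1$ that
\begin{equation}\label{small}
\e N\Lambda^3\to0,\qquad\text{and hence}\qquad \e\Lambda^4\to0 .
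\end{equation}

Both correctors use the following principle. Let $\|\cdot\|_r$ be norms that increase with $r\in[r_0/2,r_0]$, and let $d=r_0/(2N)$. Suppose that a map $\Psi$ satisfies
\begin{equation}\label{it}
\|\Psi0\|_{r_0}\le K/2,\qquad \|\Psi h-\Psi h'\|_{r-d}\le\tfrac12\|h-h'\|_r\quad\text{if }\|h\|_r,\|h'\|_r\le K .
\end{equation}
By induction, $\|\Psi^{n+1}0-\Psi^n0\|_{r_0-nd}\le2^{-n-1}K$ for $n\le N$. Thus $h=\Psi^N0$ satisfies
\begin{equation}\label{it2}
\|h\|_{r_0/2}\le K,\qquad\|\Psi h-h\|_{r_0/2}\le2^{-N}K .
\end{equation}

Let $T_1=T+t_0$ and $J=[-2t_0,T_1]$.

\begin{lemma}\label{LI}
Let $U$ be a solution of \eqref{E} on $J\times\R$ of Gevrey class $\sigma$, constant for large $\pm x$, with $|M_U|_{2\beta_1}$ bounded. There is a function $g^I$, supported in a bounded set of $(t,x)$ independent of $\e$, such that
\[
|\partial_{t,x}^\alpha g^I|_{\beta_1}\le C^{|\alpha|+1}|\alpha|!^\sigma,\qquad |\cR(M_U+\e g^I)|'_{\beta_1}\le C2^{-N}\quad\text{for }t\ge-t_0 .
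\]
If $u_\perp$ is constant on an open union of particle paths, then $g^I$ is even in $\xi_\perp-u_\perp$ there.
\end{lemma}

\begin{proof}
Write $M=M_U$ and $D=\partial_t+\xi_1\partial_x$. By \eqref{E}, $DM$ is microscopic. Let $\vartheta(t)$ be a Gevrey cutoff that vanishes near $-2t_0$ and equals $1$ for $t\ge-t_0$. All unknowns will vanish near $t=-2t_0$.

Given a microscopic $h$, solve
\begin{equation}\label{V}
V_t+(\cA V)_x=-[\xi_1h]_x,
\end{equation}
where $\cA$ is the flux Jacobian of \eqref{E} at $U$. Let $k\in\mathfrak N_M$ have moments $V$, and put $g=k+h$. Since $[\xi_1k]=\cA V$, the function $Dg$ is microscopic. Define
\[
\Psi h=L_M^{-1}\{\vartheta DM+\e Dg-\e Q(g,g)\},
\]
with the inverse taken in the microscopic functions. For $t\ge-t_0$ we have $\cR(M+\e g)=\e L_M(\Psi h-h)$.

Set
\[
\|v\|_{t,r}=\sum_{n\ge0}\frac{r^n}{n!^\sigma}\max_{|\alpha|=n}\sup_x|\partial^\alpha v(t,x)|,
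\]
using the appropriate norm in $\xi$. These norms are submultiplicative. For $r$ in a compact subset of $(0,\infty)$ they satisfy $\|\partial v\|_{t,r-d}\le Cd^{-\sigma}\|v\|_{t,r}$. The operator $L_M^{-1}$, the map $V\mapsto k$, and the eigenvalues and a basis of eigenvectors of $\cA$ are analytic in $U$. So they, and $\vartheta DM$, have bounded norms for small $r$.

Diagonalize $V_t+(\cA V)_x=S$, apply $n$ derivatives, and integrate along characteristics. The commutator term with $i\ge1$ derivatives on an eigenvalue has $n-i+1$ derivatives on the unknown. In our norms it carries the factor
\[
\binom ni^{1-\sigma}(n-i+1)^\sigma\le n-i+1 .
\]
The commutators are therefore bounded by $Cr\partial_r\|\cdot\|_{t,r}$, and the same is true for finite partial sums. They are absorbed by letting the radius decay at a large rate $C_1$. Gronwall's inequality gives
\[
\|V\|_{t,re^{-C_1t}}\le C\int_{-2t_0}^t\|S\|_{t',re^{-C_1t'}}\,dt' .
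\]

Now put $\|v\|_r=\sup_t\|v\|_{t,re^{-2C_1t}}$ for $r\le r_0$, with $r_0$ small. To bound $V$ at time $t$ in $\|\cdot\|_{r-d}$, we need the source at time $t'$ with radius $(r-d)e^{-C_1(t+t')}$. This is less than $re^{-2C_1t'}$ by at least $c(d+t-t')$. Hence the solution of \eqref{V} obeys
\begin{equation}\label{gain}
\|V\|_{r-d}\le C\|h\|_r\int_0^\infty(d+s)^{-\sigma}ds\le Cd^{1-\sigma}\|h\|_r .
\end{equation}

For $d$ comparable to $1/N$, a derivative costs $CN\Lambda$ and \eqref{gain} costs $C\Lambda$. So we may take $K=O(1)$, and the Lipschitz constant in \eqref{it} is at most $C\e N\Lambda^2\to0$. Now \eqref{it2}, and \eqref{gain} with $d=r_0/4$, give the stated bounds. By finite speed of propagation, all iterates are supported in one cone $|x|\le C+C(t+2t_0)$.

On the set in the last assertion, $W=\int(\xi_\perp-u_\perp)k\,d\xi$ solves
\[
W_t+(u_1W)_x=-\partial_x\int\xi_1(\xi_\perp-u_\perp)h\,d\xi .
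\]
If $h$ has the stated symmetry there, then $W=0$. So $g$ and $\Psi h$ have the symmetry too.
\end{proof}

We apply the lemma to $U^m$ and write $f^I=M_{U^m}+\e g^I$.

\subsection{Corrector II}

Consider one shock in its normalized frame, located at $x=0$, and put $z=x/\e$. We keep the notation for the time intervals. There is $d_0>0$ such that, for $x\le d_0$, $M_{U^m}=M_+$ and $g^I$ is even.

Let $p$ be the product of $g^I$ and a Gevrey cutoff. The cutoff equals $1$ for $t\le T$, $|x|\le d_0/2$, and it vanishes for $|x|\ge d_0$ and for $t$ near $T_1$. Let $\chi(z)$ be smooth, with $\chi=0$ for $z\le0$ and $\chi=1$ for $z\ge1$. For $t\le T$ and $x\le d_0/2$, a direct computation gives
\begin{equation}\label{resII}
\cR(F+\e\chi p+\e g)=\chi\cR(f^I)+\e\mathcal N(g),
\end{equation}
where
\begin{align*}
\mathcal N(g)&=\e g_t+\cL_Fg-S-\e Q(2\chi p+g,g),\\
S&=-\chi'\xi_1p+2\chi Q(F-M_+,p)+\e(\chi^2-\chi)Q(p,p).
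\end{align*}

Let $\gamma=\gamma_0/2$, and let $c_*$ exceed the characteristic speeds of $M_-$. Define
\[
w_1=e^{\gamma\min\{0,\ z+c_*(T_1-t)/\e\}},\qquad w=e^{-\gamma\max(z,0)}w_1,\qquad w_0=e^{-\gamma|z|}w_1 .
\]

\begin{lemma}\label{LII}
There is $g^{II}$ on $J\times\R$ with $|g^{II}|_b\le C\Lambda^2w$ and $|\mathcal N(g^{II})|_b'\le C\Lambda^22^{-N}$.
\end{lemma}

\begin{proof}
All unknowns now vanish near $t=T_1$. For $j\in\R^3$, let $k(j)$ be the even element of $\mathfrak N_{M_-}$ with flux $j$, and put $Bj=[k(j)]$. The eigenvalues of $B$ are $1/c_i$, where $c_i>0$ are the three distinct characteristic speeds of $M_-$.

Let $j=\mathcal Jv$ solve $\e Bj_t+j_z=v$. In each characteristic component,
\begin{equation}\label{Jop}
\mathcal Jv(t,z)=-\int_0^\infty v(t+\e s/c_i,\,z+s)\,ds .
\end{equation}
For $\omega=w$ or $w_0$, define
\[
\|v\|_{\omega,r}=\sup_{t\in J}\sum_{n\ge0}\frac{(re^t)^n}{n!^\sigma}\sup_{t'\ge t,\ z\in\R}\frac{|\partial_t^nv(t',z)|}{\omega(t',z)} .
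\]
Here $|\cdot|$ is the Euclidean norm, or the pointwise norm used in $\cX$ or $\cY$; for $p$ and $g$ it is $|\cdot|_b$. The weights $w_1$ and $w$ do not increase along the paths in \eqref{Jop}, and $\int_z^\infty e^{-\gamma|z'|}dz'\le Ce^{-\gamma\max(z,0)}$. Therefore
\begin{equation}\label{Jest}
\begin{gathered}
\|v_t\|_{\omega,r-d}\le Cd^{-\sigma}\|v\|_{\omega,r},\qquad \|\mathcal Jv\|_{w,r}\le C\|v\|_{w_0,r},\\
\|\e\mathcal Jv_t\|_{w,r-d}\le Cd^{1-\sigma}\|v\|_{w,r}.
\end{gathered}
\end{equation}
For the last bound, write $\e\,ds=c_i\,dt'$ and argue as in \eqref{gain}, using $re^{t'}-(r-d)e^t\ge c(d+t'-t)$ for $t'\ge t$. For small $r_0$, the unweighted norm of $p$ with radius $2r_0$ is bounded, and $\|S\|_{w_0,2r_0}\le C$.

Put $Pv=v-\xi_1k([v])$. This is a projection onto the microscopic functions, and it annihilates $\xi_1k(j)_z$. Our unknown is a pair $h=(h_0,h_1)$ of $\cX$-valued functions of $t$, with norm
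\[
\|h\|_r=\|h_0\|_{w_0,r}+\Lambda^2\|h_1\|_{w,r}.
\]
Given $h$, set
\begin{gather*}
j=\mathcal J\big([S]-\e[h_0+h_1]_t\big),\qquad g=k(j)+h_0+h_1,\\
\Psi_0h=\mathcal S\,L_Fk(j),\qquad \Psi_1h=\mathcal S\big\{P(S-\e g_t)+\e Q(2\chi p+g,g)\big\}.
\end{gather*}
The definition of $j$ says that $[\mathcal N(g)]=0$. Hence
\begin{equation}\label{Nres}
\mathcal N(g)=P\mathcal N(g)=\cL_F(h_0+h_1-\Psi_0h-\Psi_1h).
\end{equation}

Since $L_Fk(j)=2Q(F-M_-,k(j))$, Proposition \ref{Pprof} gives $\|\Psi_0h\|_{w_0,r}\le C\|j\|_{w,r}$. We may take $K=C\Lambda^2$ in \eqref{it}. Denote differences by $\Delta$. By \eqref{Jest},
\begin{align*}
\|\Delta j\|_{w,r-d/2}&\le C(\e N\Lambda+\Lambda^{-1})\|\Delta h\|_r,\\
\Lambda^2\|\Delta\Psi_1h\|_{w,r-d}&\le C\e\Lambda^2(N\Lambda+K)\|\Delta h\|_r .
\end{align*}
Both factors tend to zero, by \eqref{small} and because $\Lambda\to\infty$. The lemma follows from \eqref{it2} and \eqref{Nres}.
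\end{proof}

\subsection{Superposition of Waves}

The function $F+\e\chi p+\e g^{II}$ differs from $f^I$ by $O(e^{-c/\e})$ on $d_0/4\le x\le d_0/2$. Thanks to the weight $w_1$, it differs from $M_-$ by $O(e^{-c/\e})$ for $x\le-X$, if $X$ is a large constant. For each shock, join these three functions by a partition of unity. Since $\e\Lambda^2\le C\sqrt\e$ and $\kappa'>\kappa$, Lemmas \ref{LI} and \ref{LII} and \eqref{resII} give the following.

\begin{proposition}\label{Papp}
For every $\kappa\in(0,1)$ and all small $\e$ there is a continuous $f^a$ on $[-t_0,T]\times\R\times\R^3$ with
\[
|f^a-f^0|_{2\beta}\le C\sqrt\e,\qquad|\cR(f^a)|_\beta\le\exp(-\e^{-\kappa}).
\]
Outside a bounded $x$-interval independent of $\e$, it equals the Maxwellians of the end states of $U^\delta$.
\end{proposition}

For small $\e$ we have $\nu_{f^a}\ge\nu_1\jx$ with a fixed $\nu_1>0$. On any fixed ball $|\xi|\le R$ we also have $f^a\ge c_R>0$.

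\section{Proof of Main Results}

\subsection{Reformulation of the Problem}

Put $\tau=t/\e$, $y=x/\e$, $\tau_1=T/\e$ and $f=f^a+g$. Then \eqref{B} becomes
\begin{equation}\label{lin}
g_\tau+\xi_1g_y=L_{f^a}g+S,\qquad 0\le\tau\le\tau_1,
\end{equation}
with $S=Q(g,g)-\cR(f^a)$. The main theorems will follow from the next one.

\begin{theorem}\label{T3}
Fix $\delta$ and $T$. For all small $\e$, equation \eqref{B} has a solution $f\ge0$ on $[0,T]$ with $|f-f^0|_\beta\le C\sqrt\e$. Its initial datum satisfies $\sup_x|f_x(0)|_\beta<\infty$.
\end{theorem}

\subsection{Linear Estimates}

The following proposition takes the place of a stability hypothesis. It is proved in Section \ref{A2}.

\begin{proposition}\label{Pspec}
Let $F$ be as in Proposition \ref{Pprof}, let $0<2b'<b$, and let $A=-\xi_1\partial_z+L_F$ act on $H=L^2(\R;\hh_{b'})$. There are an integer $m\ge1$ and a real projection $\Pi$ of finite rank commuting with $A$, such that the spectrum of $A$ on $\Pi H$ lies in $\{\re\lambda>0\}$ and
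\[
\|e^{\tau A}(1-\Pi)\|\le C(1+\tau)^m,\qquad\tau\ge0 .
\]
If $F$ is replaced by a constant Maxwellian $M$ with $|M|_{2b'}<\infty$, this holds with $\Pi=0$ and $m=1$, locally uniformly in $M$.
\end{proposition}

We also need a form of the $L^2$--$L^\infty$ argument of Guo \cite{Guo}.

\begin{lemma}\label{Linf}
Let $g$ solve \eqref{lin} and be bounded in $E_\beta$. Let $\eta\ge0$, and put
\[
Y=\sup_{\tau,y}e^{-\eta\tau}|g|_\beta,\qquad Y_1=\sup_{\tau,y_0}e^{-\eta\tau}\int_{|y-y_0|\le1}\int|g|\,d\xi\,dy .
\]
Then $Y\le C(I_0+Y_1)$, where $I_0=\sup|g(0)|_\beta+\sup e^{-\eta\tau}|S|'_\beta$.
\end{lemma}

\begin{proof}
Let $n=e^{-\eta\tau}\int|g|\,d\xi$. By Lemma \ref{LK}(2), for each $\alpha>0$,
\begin{equation}\label{duh}
e^{\beta|\xi|^2-\eta\tau}|g(\tau,y,\xi)|\le CI_0+\alpha Y+C_\alpha\int_0^\tau e^{-\nu_1s}n(\tau-s,y-s\xi_1)\,ds .
\end{equation}
Moreover
\[
\int e^{-\beta|\xi|^2}n(\tau-s,y-s\xi_1)\,d\xi\le C\min\{Y,(1+1/s)Y_1\}.
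\]
Multiply \eqref{duh} by $e^{-\beta|\xi|^2}$ and integrate, using the first bound for small $s$. This gives $n\le CI_0+\alpha'Y+C_{\alpha'}Y_1$ for each $\alpha'>0$. Insert it in \eqref{duh} with $\alpha=1/4$, and take $\alpha'$ small.
\end{proof}

\begin{proposition}\label{Plin}
There is $\kappa_0<1$, independent of $\kappa$, such that the following holds for small $\e$. Let $g_0$ and $S$ be continuous and bounded in $E_\beta$ and $E_\beta'$. There is a smooth $\phi(y,\xi)$, linear in $(g_0,S)$, such that the solution of \eqref{lin} with $g(0)=g_0+\phi$ satisfies
\[
\sup|g|_\beta\le\exp(C\e^{-\kappa_0})\big(\sup|g_0|_\beta+\sup|S|'_\beta\big).
\]
The function $\phi$ has compact support, and it vanishes outside a ball in $\xi$ independent of $\e$.
\end{proposition}

\begin{proof}
Let the shocks lie on the lines $y=y_j(\tau)$. For each one, take $A_j,H_j,\Pi_j$ from Proposition \ref{Pspec} in its normalized frame, with $b'$ so small that $E_\beta'$ is mapped into $\hh_{b'}$. Let $m\ge1$ be a common exponent. By density there is a finite-dimensional space $\mathcal V_j\subset C_c^\infty$ which $\Pi_j$ maps bijectively onto $\Pi_jH_j$. Let $\chi_j$ be a fixed cutoff function of $\sqrt\e\,|y-y_j(\tau)|$, equal to $1$ on $[0,1]$ and to $0$ beyond $2$.

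We seek $\phi=\sum\phi_j$, with $\phi_j\in\mathcal V_j$, such that
\begin{equation}\label{term}
\Pi_j(\chi_jg)(\tau_1)=0\qquad\text{for each }j .
\end{equation}
The Cauchy problem for \eqref{lin} is well posed because $K_{f^a}$ is bounded on $E_\beta$. So \eqref{term} is a square linear system for $\phi$. It suffices to prove the estimate assuming \eqref{term}, since this also gives injectivity, and hence solvability.

Take $\eta=\e^{1/(8m+8)}$ in Lemma \ref{Linf}, and put
\[
I=\sup|g_0|_\beta+\sup|S|'_\beta,\qquad Z=\e^{-1/4}(I+\sqrt\e\,Y).
\]

\emph{Near a shock.} The support of $\chi_j$ has length $O(\e^{-1/2})$. On it, both $f^a-F$ and the derivatives of $\chi_j$ are $O(\sqrt\e)$. Thus, in the normalized frame, $G=\chi_jg$ solves $G_\tau=A_jG+S_j$ with $\|S_j(\tau)\|_{H_j}\le Ce^{\eta\tau}Z$. The constant change of time unit in this frame affects only the constants.

Solve for $\Pi_jG$ backward from \eqref{term}. This gives $\|\Pi_jG(\tau)\|\le Ce^{\eta\tau}Z$. Since $\Pi_j\phi_j=\Pi_jG(0)-\Pi_j(\chi_jg_0)$, every norm of $\phi_j$ is $O(Z)$. Now solve for $(1-\Pi_j)G$ forward. We obtain
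\begin{equation}\label{loc}
\|G(\tau)\|\le C\eta^{-m-1}e^{\eta\tau}Z .
\end{equation}

\emph{Away from the shocks.} Take a point $(\tau,y)$ with $|y-y_j(\tau)|\ge\frac12\e^{-1/2}$ for all $j$. Cut $g$ off, in both variables, to a box of side $c\e^{-1/2}$ around this point. In the box, $f^a$ is within $O(\sqrt\e)$ of a constant Maxwellian from a compact family. The last assertion of Proposition \ref{Pspec}, with $b'=\beta/2$, gives \eqref{loc} again.

It follows that $Y_1\le C\eta^{-m-1}Z=C\e^{-1/8}Z$. By Lemma \ref{Linf},
\[
Y\le C\e^{-3/8}I+C\e^{1/8}Y .
\]
Hence $\sup|g|_\beta\le C\e^{-3/8}e^{\eta T/\e}I$. This is the assertion, with $\kappa_0=1-1/(8m+8)$.
\end{proof}

\subsection{Completion of the Proofs}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $\kappa\in(\kappa_0,1)$ in Proposition \ref{Papp}. Lemma \ref{Lpos}, applied to $f^a$ for $-t_0/\e\le\tau\le0$, gives
\[
|(f^a)^-(0)|_\beta\le C\exp(-\e^{-\kappa}).
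\]
The positive part of $f^a(0)$ is uniformly continuous in $x$ with values in $E_\beta$. Mollify it in $x$ on a sufficiently small scale, and call the result $f^a(0)+g_0$. Then $f^a(0)+g_0\ge0$ and $|g_0|_\beta\le C\exp(-\e^{-\kappa})$.

Map $g$ to the solution given by Proposition \ref{Plin} with data $g_0$ and $Q(g,g)-\cR(f^a)$. Since $\kappa>\kappa_0$, this is a contraction of the ball $\sup|g|_\beta\le\exp(-\frac12\e^{-\kappa})$. Its fixed point gives a solution $f=f^a+g$.

The correction $\phi$ tends to zero with $\e$, and it is supported where $f^a\ge c>0$. So $f(0)\ge0$. Lemma \ref{Lpos} with $S=0$ now gives $f\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Theorem \ref{T3} with $\delta=1/n$ and $T=n$. Choose $\e_n\downarrow0$ so that, for $\e\le\e_n$, the solution exists, $|f-f^0|_\beta\le1/n$, and $|f^0-M_{U^\delta}|_\beta\le1/n$ at distance at least $1/n$ from the shocks. Let $f^\e$ be this solution when $\e_{n+1}<\e\le\e_n$. The exponent $\beta$ and the bound on $f^0$ do not depend on $n$, and $U^\delta\to\widetilde U$ uniformly on $\Sigma_{h,T}$. The theorem follows.
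\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We use the following case of \cite[Theorem 1]{DHM}, rescaled to our units. Fix $\ell,\e,T$. Let $f\ge0$ solve the Boltzmann equation on $[0,T]\times(\R/\ell\mathbf Z)^3$, with $|f|_\beta$ and $|\nabla_Xf(0)|_\beta$ bounded for some $\beta>0$. Start the spheres from the grand canonical ensemble with density $f(0)$, and let $d\to0$ with $\pi\mu d^2=1/\e$. Then the one- and two-particle correlation functions, divided by $\mu$ and $\mu^2$, converge in $L^1$ to $f$ and $f\otimes f$, uniformly on $[0,T]$.

We need a periodic version of Theorem \ref{T3} with $\delta=1/n$ and $T=n$. The eigenvectors of \eqref{E} span the tangent space at every state. So the right end state of $U^\delta$ can be joined to the left one by finitely many arcs of their integral curves. Each arc gives a Gevrey simple wave, which stays smooth on $J$ if it is spread over a long enough interval. Placed far apart, these waves form a flow to which Lemma \ref{LI} applies with a smaller $\beta_1$. We decrease $\beta$ accordingly.

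Attach the resulting approximate solution to $f^a$, far to the right of $x=n$. The new function equals one Maxwellian at both ends, so it extends periodically with a large period $\ell_n\ge2n$. The proofs of Proposition \ref{Plin} and Theorem \ref{T3} apply to periodic functions, because their cutoffs have supports shorter than a period. For a small $\e_n\le1/n$ we obtain a periodic solution within $1/n$ of $f^0$ in $L^1_\xi$ on $[0,n]\times[-n,n]$. As in the previous proof, these solutions converge to $M_{\widetilde U}$ in $L^1_{\rm loc}$ at every time.

Regard them as independent of $X_2,X_3$. Choose $d_n\le\e_n/n$ so small that the two $L^1$ errors above are at most $1/n$. The mean of the random variable in Theorem \ref{T2} then converges to the stated integral, and its variance tends to zero.
\end{proof}

\section{Appendices}

\subsection{Proof of Proposition \ref{Pprof}}\label{A1}

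Expand $M^{5/8+s}=M_0+se_1+s^2e_2+O(s^3)$. The fluxes of $e_1$ and $e_2$ are $0$ and $(0,0,-4)$. With $L=L_{M_0}$ we have $Le_1=0$ and $Le_2+Q(e_1,e_1)=0$. By a \emph{solution} we mean a function $F\in M_0+a^2e_2+\cX$ satisfying \eqref{prof}, where $0\le a\le a_1$. Its flux is $(1,1,\cE)$.

In Steps 1--4, $F$ is a nonnegative solution for some small $b>0$, and $\rho=\int F\,d\xi$. The Cauchy--Schwarz inequality gives $\rho\ge1$. The constants in Steps 2--4 depend only on $a_1$.

\medskip\noindent\underline{Step 1. Limits at infinity.}
Let $Z=\int|\xi_1||\xi|^4F\,d\xi$. Since $\cE-1$ is bounded below,
\[
c\jx^2\le\cE-2\xi_1+|\xi|^2=\int\zeta_1|\zeta-\xi|^2F(\zeta)\,d\zeta\le C\nu_F(\xi)^{1/2}(Z+|\xi|^3)^{1/2}.
\]
Hence
\begin{equation}\label{nu}
\nu_F\ge c\jx/(1+Z).
\end{equation}
In particular $F=T_FQ^+(F,F)$, where
\begin{equation}\label{mild}
T_FS(z,\xi)=\int_0^\infty\exp\Big(-\int_0^s\nu_F(z-s'\xi_1,\xi)\,ds'\Big)S(z-s\xi_1,\xi)\,ds .
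\end{equation}
By Lemma \ref{LK}(3), the translates of $F$ are precompact for locally uniform convergence. If $F(z,\cdot)$ is positive on a ball, then $Q^+(F,F)$, and so $F$, is positive on the concentric ball $\sqrt2$ times as large. Thus $F>0$.

Let
\[
\mathcal H=\int\xi_1F\log F\,d\xi,\qquad
\mathcal D=\frac14\iiint|\xi-\xi_*|(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\,d\Omega\,d\xi_*d\xi .
\]
Then $\mathcal H(z_2)+\int_{z_1}^{z_2}\mathcal D\le\mathcal H(z_1)$ for $z_1<z_2$. To see this, multiply \eqref{prof} by $\log(Fe^{b|\xi|^2}+\alpha)$. The symmetrized integrand is at least $-C\alpha|\log\alpha|$ times a Gaussian, so Fatou's lemma applies as $\alpha\to0$.

Since $\mathcal H$ is bounded, $\mathcal D$ is integrable. Every limit of translates to $\pm\infty$ has zero dissipation. It is therefore a local Maxwellian, hence constant, hence $M_-$ or $M_+$. It follows that
\begin{equation}\label{D}
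\int_\R\mathcal D\,dz\le C(a_1).
\end{equation}
We have $\partial_u\mathcal H(M^u)=4(u-\frac58)/(u(1-u))$. So $\mathcal H(M_-)>\mathcal H(M_+)$ for $a>0$. Thus either $F$ is a constant $M_\pm$, or $a>0$ and $F(\pm\infty)=M_\pm$.

\medskip\noindent\underline{Step 2. Lower bound for the collision frequency.}
Put $n(\lambda)=\sup_z\int_{|\xi|\ge\lambda}F\,d\xi$. For fixed $\xi,\xi_*$, the component $\xi_1'$ is uniformly distributed on an interval of length $|\xi-\xi_*|$, and $|\xi'|^2\le|\xi|^2+|\xi_*|^2$. So for nondecreasing $\varphi\ge0$ and $G\ge0$,
\begin{equation}\label{arch}
\int\varphi(|\xi|^2)Q^+(G,G)\,d\xi_\perp\le\iint\varphi(|\zeta|^2+|\zeta_*|^2)G(\zeta)G(\zeta_*)\,d\zeta\,d\zeta_* .
\end{equation}
In particular $\int_{|\xi|\ge\lambda}Q^+(F,F)\,d\xi_\perp\le2\rho\,n(\lambda/2)$.

Since $F$ is even, $\nu_F\ge\rho|\xi_\perp|$. Thus $q=\int_{|\xi_\perp|\ge\lambda/2}F\,d\xi_\perp$ satisfies
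\[
\xi_1q_z+\tfrac12\lambda\rho q\le2\rho\,n(\lambda/4),
\]
and so $q\le4n(\lambda/4)/\lambda$. Use this for $|\xi_1|<2^{-8}\lambda$. We get
\begin{equation}\label{rec}
n(\lambda)\le\frac1{32}n(\lambda/4)+\sup_z\int_{|\xi_1|\ge2^{-8}\lambda}F\,d\xi .
\end{equation}
The last term is at most $C\lambda^{-2}$, because $\int\xi_1^2F=1$. The quantity $\sup\lambda^2n(\lambda)$ is finite, so \eqref{rec} gives
\begin{equation}\label{tail}
n(\lambda)\le C\lambda^{-2}.
\end{equation}

For $G\ge0$ let $m_k=\int|\xi|^kG\,d\xi$. With $E=|\xi|^2+|\xi_*|^2$, the variable $|\xi'|^2$ is uniform on a subinterval of $[0,E]$ centered at $E/2$. So the mean of $|\xi'|^k$ is at most $2E^{k/2}/(k+2)$. Together with log-convexity of moments, this gives Povzner's inequality, cf.\ \cite{Bo}: for even $k\ge4$,
\begin{equation}\label{pov}
\int|\xi|^kQ^+(G,G)\,d\xi\le\frac4{k+2}m_0m_{k+1}+C_km_1m_k .
\end{equation}

Take $G=F$ and $k=4$. By \eqref{tail}, $m_1\le C\rho$ and $m_4\le C\lambda^2+m_5/\lambda$ for all $\lambda>0$. Also $\nu_F\ge\rho|\xi|-m_1$. Split $Z=Z_++Z_-$ according to the sign of $\xi_1$, and use the mass coordinate $d\mu=\rho\,dz$. Then
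\[
\frac d{d\mu}(Z_+-Z_-)+\frac14m_5\le C,\qquad \pm\frac{dZ_\pm}{d\mu}\le Cm_5,\qquad Z\le m_5 .
\]
Integrating the first inequality against $e^{-|\mu-\mu_0|/8}$ bounds the integral of $m_5$ over every unit interval. The other two then give $Z\le C$. By \eqref{nu},
\begin{equation}\label{nu0}
\nu_F\ge\nu_0\jx .
\end{equation}

\medskip\noindent\underline{Step 3. Upper bound for the density.}
The region $|\xi|<\lambda_0$ contributes at most $C\lambda_0$ to $\cE=\int\xi_1|\xi|^2F$. The region $|\xi|>\lambda_1$ contributes at most $Z/\lambda_1^2$. We can thus fix $\lambda_0,\lambda_1$ so that $\int_{\lambda_0\le|\xi|\le\lambda_1}F\ge c$ for all $z$.

Consider the set of collisions with
\[
\lambda_0\le|\xi|\le\lambda_1,\qquad|\xi_*|\le\lambda_0/8,\qquad|\xi'|,|\xi_*'|\ge\lambda_0/8 .
\]
Given the first two conditions, the third holds with probability at least $3/7$, by the uniform distribution of $\xi_1'$ and $\xi'_{*1}$. By \eqref{tail}, the integral of $|\xi-\xi_*|FF_*$ over this set is at least $c(\rho-C)$, while that of $|\xi-\xi_*|F'F_*'$ is at most $C$. The function $(s-s')\log(s/s')$ is convex and homogeneous of degree one. Jensen's inequality therefore gives $\mathcal D\ge c\rho\log\rho$ where $\rho$ is large. By \eqref{D}, for large $R$,
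\[
\int_{\{\rho>R\}}\rho\,dz\le C/\log R .
\]

Let $n_*=\sup\lambda^{1/2}n(\lambda)$, which is finite. Each component of $\{\rho>R\}$ is a bounded interval with $\rho=R$ at its ends. Integrate $\xi_1F_z\le Q^+(F,F)$ from the incoming end and use \eqref{arch}. For every $z$ this gives
\[
\int_{|\xi_1|\ge\lambda}F\,d\xi\le2R+\frac C{\log R}\int_\lambda^\infty n(s/2)\frac{ds}s\le2R+\frac{Cn_*}{\lambda^{1/2}\log R}.
\]
Insert this in \eqref{rec} for $\lambda\le1$, and use \eqref{tail} for $\lambda\ge1$. We find
\[
n_*\le\Big(\frac1{16}+\frac C{\log R}\Big)n_*+2R+C .
\]
Fixing a large $R$ gives $n_*\le C$.

Now \eqref{arch} and \eqref{nu0} yield $\int F\,d\xi_\perp\le C|\xi_1|^{-1/2}\sup\rho$. So $\rho\le C\alpha^{1/2}\sup\rho+\alpha^{-2}$ for every $\alpha>0$. Taking $\alpha$ small and recalling \eqref{tail}, we obtain $\int(1+|\xi|)F\,d\xi\le K_0$.

\medskip\noindent\underline{Step 4. Gaussian bound.}
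Let $G=e^{s\min(|\xi|^2,R^2)}F$ with $s\ge0$, and let $m_k$ now denote its moments. Then
\begin{equation}\label{G}
\xi_1G_z+\nu_0\jx G\le Q^+(G,G).
\end{equation}
Suppose that $\sup(m_0+m_1)\le2K_0$. Fix an even $k\ge4$ with $8K_0/(k+2)\le\nu_0/2$. By \eqref{pov},
\[
\partial_z\int\xi_1|\xi|^kG\,d\xi+\frac{\nu_0}4m_{k+1}\le C .
\]
As in Step 2, this implies $\int|\xi_1||\xi|^kG\le C$. By \eqref{arch} and \eqref{G}, $\int|\xi|^kG\,d\xi_\perp\le C\sup m_k$. Splitting at a small value of $|\xi_1|$ gives $m_k\le C$.

Consequently $m_0+m_1\le e^{s\lambda^2}K_0+C\lambda^{1-k}$ for $\lambda\ge1$. This is at most $\frac32K_0$ if $\lambda$ is fixed large and $s\le\beta_0$, with $\beta_0$ small. By continuity in $s$, the bound $m_0+m_1\le2K_0$ holds at $s=\beta_0$, uniformly in $R$.

Let $G_\infty=\sup G$, which is finite. In \eqref{carl} we have $A_G(n)^2\le G_\infty\int_0^\infty G(\xi+rn)r^3dr$. Hence
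\[
\|A_G\|_{L^2}^2\le G_\infty\nu_G\le CG_\infty\jx,\qquad \|A_G\|_{L^1}=\int\frac{G(\zeta)}{|\xi-\zeta|}\,d\zeta\le CG_\infty^{1/3}.
\]
Separating the low spherical harmonics gives $(A,\mathcal TA)\le\alpha\|A\|_{L^2}^2+C_\alpha\|A\|_{L^1}^2$. So \eqref{G} yields $G_\infty\le C\alpha G_\infty+C_\alpha G_\infty^{2/3}$, and $G_\infty\le C$. Letting $R\to\infty$, we get
\begin{equation}\label{gauss}
|F|_{\beta_0}\le C_0 .
\end{equation}

\medskip\noindent\underline{Step 5. Compactness.}
From now on $b<\beta_0$ is fixed. Define the polynomial map $\Phi:\R\times\cX\to\cY\times\R$ by
\[
\Phi(a,g)=\Big(\xi_1F_z-Q(F,F),\ \int F(0,\xi)\,d\xi-\frac85\Big),\qquad F=M_0+a^2e_2+g .
\]
Let $\mathcal Z$ be the set of its zeros with $0<a<a_1$ and $F\ge0$. The second component excludes the constants $M_\pm$. So each such $F$ joins $M_-$ to $M_+$, and is bounded below on every set $\R\times\{|\xi|\le R\}$. Lemma \ref{Lpos}, applied to stationary solutions, shows that all nearby zeros are nonnegative. Thus $\mathcal Z$ is open in the zero set of $\Phi$.

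Take a sequence in $\mathcal Z$ with $a_n\to a\in(0,a_1)$. By \eqref{nu0}, \eqref{gauss} and Lemma \ref{LK}(3), a subsequence of $F_n$ converges in $E_b$, locally uniformly in $z$. The limit $F$ belongs to $\mathcal Z$.

Let $z_n\to+\infty$. By monotonicity, the entropy flux of any limit of $F_n(\cdot+z_n)$ lies between $\mathcal H(M_+)$ and $\mathcal H(F(z))$, for every $z$. So it is identically $\mathcal H(M_+)$, and by Step 1 the limit is $M_+$. The same argument applies at $-\infty$. Therefore $F_n\to F$ uniformly in $z$, and by \eqref{prof} the convergence holds in the norm of $\cX$. The projection $\mathcal Z\to(0,a_1)$ is thus proper.

If instead $a_n\to0$, every limit of translates is $M_0$, so $F_n\to M_0$ in the same norm.

\medskip\noindent\underline{Step 6. The linearized operator.}
Let $F_n$ be translates of a nonnegative solution. Let $g_n$ be bounded in $\cX$, with $\cL_{F_n}g_n\to0$ in $\cY$. Then $g_n=T_{F_n}K_{F_n}g_n+o(1)$. By Lemma \ref{LK}(2) and (3), a subsequence converges in $E_b$, locally uniformly in $z$, to a null vector of the limiting operator.

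If $M$ is constant and $\cL_Mg=0$ with $g\in\cX$, Lemma \ref{LM} shows that the Fourier transform of $g$ is supported at the origin. So $g$ is a constant in $\mathfrak N_M$ with zero flux. This forces $g=0$ for $M=M_\pm$ with $a>0$, and $g\in\R e_1$ for $M=M_0$. Arguing by contradiction, and translating to points where $|g_n|_b$ is nearly maximal, we deduce
\begin{equation}\label{low}
\|g\|_\cX\le C\|\cL_{M_\pm}g\|_\cY\qquad(a>0).
\end{equation}

Now let $F$ belong to $\mathcal Z$, and let $g_n$ be bounded with $\cL_Fg_n\to0$. Subtract a local limit from a subsequence. The difference tends to zero in $\cX$, since otherwise its translates would give a nonzero null vector of $\cL_{M_\pm}$. Hence $\cL_F$, and with it $D_g\Phi$, has finite-dimensional kernel and closed range. The index of such operators is locally constant. So the subset $\mathcal Z_0$ on which $D_g\Phi$ has index zero is open and closed in $\mathcal Z$.

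To prove exponential decay, let $g=F-M_+\in\cX$. For a scalar function $\varphi(z)$,
\[
\cL_{M_+}(\varphi g)=Q(g,\varphi g)+\varphi'\xi_1g .
\]
The last term is microscopic because $g$ has zero flux. Take $\varphi=\chi(z-z_0)e^{-\gamma_0\langle z-z_1\rangle}$, with $\chi$ as in \eqref{resII}, $z_0$ large and $\gamma_0$ small. In \eqref{low}, every term can be absorbed except the one containing $\chi'$. So $|g(z_1)|_b\le Ce^{-\gamma_0z_1}$ for large $z_1$. The argument at $-\infty$ is the same. Thus assertion (1) holds at every point of $\mathcal Z$.

\medskip\noindent\underline{Step 7. Weak shocks.}
Call a zero of $\Phi$ \emph{regular} if $D_g\Phi$ is invertible there. We show that, for small $a$, $\mathcal Z$ has exactly one point over $a$, and that this point is regular. The reduction to a scalar equation follows the pattern of \cite{CN}.

For microscopic $S$, put
\[
l(S)=\int\xi_1\frac{e_1}{M_0}L^{-1}S\,d\xi .
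\]
This does not depend on the choice of $L^{-1}S$, because $e_1$ has zero flux. We have $l(\xi_1e_1)<0$, and $l(Lg)=0$ whenever $g$ has zero flux. Also $l(Le_2)>0$, since the coefficient of $|\xi|^2$ in $e_1/M_0$ is negative.

Let $\cX_0=\{h\in\cX:l(\xi_1h)\equiv0\}$ and $\cY_0=\{S\in\cY:l(S)\equiv0\}$. Then $\cL_{M_0}$ maps $\cX_0$ into $\cY_0$. It is bounded below there by the proof of \eqref{low}, since $e_1\notin\cX_0$.

It is also onto. If $S=e^{ikz}S_k(\xi)\in\cY_0$ with $k\ne0$, Lemma \ref{LM} gives a solution, and applying $[\cdot]$ and $l$ to the equation shows that it lies in $\cX_0$. A general $S\in\cY_0$ is a bounded, locally uniform limit of finite sums of such terms: cut it off, extend it antiperiodically, and take Fej\'er means. The corresponding solutions are bounded in $\cX$. By Lemma \ref{LK}(3) and \eqref{mild}, a subsequence converges to a solution for $S$.

Write $F=M_0+v(z)e_1+q$, where $q=a^2e_2+h$ and $h\in\cX_0$. Then \eqref{prof} reads
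\[
v'\xi_1e_1+\cL_{M_0}h=(a^2-v^2)Le_2+Q(2ve_1+q,q).
\]
Put $\alpha=a+\sup|v|$, and suppose that $\alpha$ and $h$ are small. Project onto $\cY_0$ along $\xi_1e_1$. The implicit function theorem determines $h=h(a,v)$, with $h=O(\alpha^2)$ and $D_vh=O(\alpha)$. What remains of $\Phi=0$ is
\[
v'=c_0(v^2-a^2)+O(\alpha^3),\qquad v(0)=O(\alpha^2),\qquad c_0=-\frac{l(Le_2)}{l(\xi_1e_1)}>0 .
\]
Here we used $\int M_0=8/5$ and $\int e_1\ne0$.

The supremum of $|v|$ is approached at points where $v'\to0$, so $\sup|v|\le2a$. With $v(z)=aV(c_0az)$ we get
\[
V'=V^2-1+O(a),\qquad V(0)=O(a).
\]
The errors are $O(a)$ in $C^1$, as maps on the ball $\sup|V|\le3$ of the bounded continuous functions. By scalar comparison, every solution tends uniformly to $-\tanh$ as $a\to0$. The linearization there is $V\mapsto(V'+2V\tanh,V(0))$. It is an isomorphism from the bounded $C^1$ functions with bounded derivative onto the bounded continuous functions times $\R$.

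Hence for small $a$ there is exactly one zero near $M_0$, and it is regular. It is nonnegative by Lemma \ref{Lpos}. By Step 5, there is no other point of $\mathcal Z$ over $a$.

\medskip\noindent\underline{Step 8. Continuation.}
Near a point of $\mathcal Z_0$ over $a_0$, the Lyapunov--Schmidt method reduces $\Phi=0$ to a real analytic system $\varphi(a,q)=0$ of $d$ equations in $(a,q)\in\R^{1+d}$. The regular zeros are those with $\det\varphi_q\ne0$.

The complexified germ of the zero set has finitely many irreducible components. Each component on which $\det\varphi_q\not\equiv0$ is a curve. On it, $a$ is not constant, and the determinant vanishes at most at the base point. Its real points form either the base point alone or one arc through that point. Indeed, if the curve is not invariant under conjugation, it meets its conjugate only at the base point. If it is invariant, conjugation lifts to an antiholomorphic involution of the normalizing disc, whose fixed set is an arc.

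The regular zeros near the base point, other than that point, therefore form an even number of half-branches. On each of them $a$ is strictly monotone.

Let $\mathfrak n(a)$ be the number of regular points of $\mathcal Z_0$ over $a$. By properness, finitely many such neighborhoods cover $\mathcal Z_0$ over an interval around $a_0$. So $\mathfrak n$ is finite and constant on each side of $a_0$ near $a_0$, and the two values have the same parity. By Step 7, $\mathfrak n=1$ for small $a$. Hence $\mathfrak n(a)$ is odd, and in particular nonzero, outside a discrete subset of $(0,a_1)$.

At a regular point, let $g=\mathcal SS$ solve $D_g\Phi\,g=(S,0)$. If $w$ is smooth and bounded below, then
\[
D_g\Phi\,(g/w)=\big(S/w-(w'/w)\xi_1g/w,\ 0\big).
\]
For small $\gamma_0$ this gives $\|g/w\|_\cX\le C\|S/w\|_\cY$. For general $w$, apply this to a mollification of $w+\alpha$ and let $\alpha\to0$. This proves assertion (2). \hfill$\Box$

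\subsection{Proof of Proposition \ref{Pspec}}\label{A2}

Write $\hh=\hh_{b'}$ and $H_\gamma=e^{-\gamma|z|}H$. Fix $\gamma>0$ with $8\gamma\le\min(\nu_0,\gamma_0)$. Since $K_F$ is bounded, $A$ generates a strongly continuous semigroup. Subscripts $\pm$ refer to the operators with $F$ replaced by $M_\pm$, and $1_\pm$ is the indicator of $\{\pm z>0\}$.

\medskip\noindent\underline{Step 1. Transport.}
For $\re\lambda>-\nu_0/4$ let $T(\lambda)=(\lambda+\xi_1\partial_z+\nu_F)^{-1}$, given as in \eqref{mild}. By Young's inequality, $\jx T(\lambda)$ is holomorphic and uniformly bounded on $wH$ whenever $|w'|\le2\gamma w$.

We claim that $\|K_FT(\lambda)\|_{H\to H}\to0$ as $|\lambda|\to\infty$, and that $1_{|z|\le X}K_FT(\lambda)$ is compact for each $X$. The operators $K_{F(z)}$ form a precompact family of compact operators on $\hh$. So it suffices to treat averages $\int g\varphi\,d\xi$, where $g=T(\lambda)S$ and $\varphi$ is bounded with compact support. We have $\|(\lambda+\nu_0+\xi_1\partial_z)g\|\le C\|S\|$ and
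\[
\int_{|\xi|\le R}|\lambda+\nu_0+ik\xi_1|^{-2}d\xi\le C_R(1+|\lambda|+|k|)^{-1}.
\]
As in \cite{GLPS}, the average is therefore bounded in $H^{1/2}(\R)$ and is $O(|\lambda|^{-1/2})$ in $L^2(\R)$. This proves the claim, which also holds for $K_\pm T_\pm$.

\medskip\noindent\underline{Step 2. The end states.}
The resolvent $R_\pm(\lambda)=(\lambda-A_\pm)^{-1}$ is the Fourier multiplier
\[
r(\lambda,k)=(\lambda+ik\xi_1-L_{M_\pm})^{-1}.
\]
By Lemma \ref{LM},
\begin{equation}\label{Rpm}
\|R_\pm(\lambda)\|\le C(1+1/\re\lambda),\qquad\re\lambda>0 .
\end{equation}
By the estimate of Step 1, $r$ exists and is bounded when $|\lambda|+|k|$ is large, $\re\lambda>-\nu_0/4$ and $|\operatorname{Im}k|\le\gamma$. Together with Lemma \ref{LM}, this shows that $R_\pm$ is holomorphic on $H$ near every nonzero point of $\{\re\lambda\ge0\}$, and bounded for large $\lambda$.

We now continue $R_\pm:H_\gamma\to H_{-\gamma}$ through $\lambda=0$. For small $(\lambda,k)$, elimination of the microscopic component gives $r=r_1+r_2\Delta^{-1}r_3$. Here the $r_i$ are holomorphic, and
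\[
\Delta(\lambda,k)=\lambda+ik\cA+O(k^2)
\]
is a $5\times5$ matrix. The flux Jacobian $\cA$ has nonzero real eigenvalues $c_j$. So $\det\Delta(0,k)$ has a zero of order exactly five at $k=0$.

Choose $\gamma'\in(0,\gamma)$ so that $k=0$ is the only singularity of $r(0,k)$ in $|\operatorname{Im}k|\le\gamma'$. By Rouch\'e's theorem, for small $\lambda$ the singularities in this strip are among the points $k=\lambda(i/c_j+o(1))$. Let $\mathcal C$ be a fixed contour in the upper half plane enclosing the points $i/c_j$ with $c_j>0$.

If $S\in H_\gamma$, then $\widehat S$ is holomorphic for $|\operatorname{Im}k|<\gamma$. For small real $\lambda>0$, a shift of contour gives
\[
2\pi R_\pm(\lambda)S=\int_{\operatorname{Im}k=\gamma'}e^{ikz}r(\lambda,k)\widehat S(k)\,dk+\oint_{\mathcal C}e^{i\lambda\zeta z}\,\lambda r(\lambda,\lambda\zeta)\widehat S(\lambda\zeta)\,d\zeta .
\]
The first term is holomorphic near $\lambda=0$, with values in $e^{-\gamma'z}H\subset H_{-\gamma}$. On $\mathcal C$, the matrix $\lambda^{-1}\Delta(\lambda,\lambda\zeta)=1+i\zeta\cA+O(\lambda)$ is invertible. So the second term is also holomorphic near $0$, and it is $O(e^{C|\lambda||z|})$. This is the desired continuation.

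Consequently
\[
N_\pm=(1-K_\pm T_\pm)^{-1}=1+K_\pm R_\pm:H_\gamma\to H_{-\gamma}
\]
is holomorphic in a connected neighborhood $\mathcal O$ of $\{\re\lambda\ge0\}$.

\medskip\noindent\underline{Step 3. A parametrix.}
Put $C_\pm=1_\pm K_\pm T_\pm-K_FT1_\pm$. For $\re\lambda>0$,
\begin{equation}\label{par}
(\lambda-A)\,T\sum_\pm1_\pm N_\pm1_\pm=1+\mathcal K,\qquad\mathcal K=\sum_\pm C_\pm N_\pm1_\pm .
\end{equation}
A characteristic joining two points of a half line stays in it. Hence
\begin{align*}
C_+={}&1_+K_+T_+1_--1_-K_FT1_+\\
&+1_+(K_+-K_F)T_+1_++1_+K_FT1_+(\nu_F-\nu_+)T_+1_+ .
\end{align*}
Each term is uniformly bounded from $H_{-2\gamma}$ to $H_{2\gamma}$. For the first two, use Step 1 with $w=e^{\mp2\gamma z}$. For the last two, use the decay of $F-M_+$. The same holds for $C_-$.

So $C_\pm:H_{-\gamma}\to H_\gamma$ is the norm limit of its truncations to $|z|\le X$, uniformly in $\lambda$. By Step 1 it is compact, and it tends to zero as $|\lambda|\to\infty$.

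Thus $\mathcal K(\lambda)$ is a holomorphic family of compact operators on $H_\gamma$ for $\lambda\in\mathcal O$. It is small for large $\lambda$ in the closed right half plane. By the analytic Fredholm theorem, $(1+\mathcal K)^{-1}$ has only finitely many poles in that closed half plane. They have finite order and principal parts of finite rank.

For $\re\lambda>0$, \eqref{Rpm} shows that $\mathcal K$ maps $H$ into $H_\gamma$ with norm at most $C(1+1/\re\lambda)$. The inverse of $1+\mathcal K$ on $H$ is $1-(1+\mathcal K)^{-1}\mathcal K$. Now \eqref{par} gives a meromorphic right inverse of $\lambda-A$ on $H$. It is the resolvent for large $\re\lambda$, so by analytic continuation it is also a left inverse.

The spectrum of $A$ in $\{\re\lambda>0\}$ therefore consists of finitely many eigenvalues of finite multiplicity. Let $\Pi$ be their Riesz projection, which is real because $A$ is. The distance from $\lambda$ to a pole on the imaginary axis is at least $\re\lambda$. So for some $m\ge1$,
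\begin{equation}\label{poly}
\|(\lambda-A)^{-1}(1-\Pi)\|\le C\big(1+(\re\lambda)^{-m}\big),\qquad\re\lambda>0 .
\end{equation}
For a constant Maxwellian, Lemma \ref{LM} gives \eqref{poly} with $\Pi=0$ and $m=1$.

\medskip\noindent\underline{Step 4. The semigroup.}
We use the Gearhart--Pr\"uss argument, cf.\ \cite{EZ}. Let $\Pi g=0$. Let $\vartheta$ be smooth, with $\vartheta(0)=0$ and $\vartheta=1$ on $[1,\infty)$. Then $v=\vartheta(\tau)e^{\tau A}g$ solves $v'=Av+\vartheta'e^{\tau A}g$ with $v(0)=0$. By \eqref{poly} and the Paley--Wiener theorem,
\[
\|e^{-\eta\tau}v\|_{L^2(\R_+;H)}\le C\eta^{-m}\|g\|,\qquad0<\eta\le1 .
\]
For $\tau\ge2$ it follows that
\[
\|e^{\tau A}g\|^2\le C\int_{\tau-1}^\tau\|v(s)\|^2ds\le Ce^{2\eta\tau}\eta^{-2m}\|g\|^2 .
\]
Taking $\eta=1/\tau$ completes the proof. \hfill$\Box$

\end{document}
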